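\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem{conj}[thmintro]{Conjecture}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbf}
\newcommand{\mr}{\mathrm}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\tM}{\widetilde{\mathcal M}}
\newcommand{\tA}{\widetilde{\mathcal A}}
\newcommand{\enuma}[1]{\begin{enumerate}[(a)] #1 \end{enumerate}}

\begin{document}

\title{On the non-standard weighted fundamental lemma}
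\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split reductive group over a non-archimedean local field of large residual
characteristic. Reversing the arrows in its Dynkin diagram yields a companion group $G'$.
We show that corresponding parahoric subalgebras of $\Lie (G)$ and $\Lie (G')$, contained in
the standard hyperspecial ones, have the same stable weighted orbital integrals.

For the hyperspecial subalgebras this proves Waldspurger's non-standard weighted fundamental
lemma, one of the two conjectures to which he reduced the twisted weighted fundamental lemma.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Consider a split connected reductive group $G$ over a non-archimedean local field $F$, and a
Levi subgroup $M$. The $G$-orbital integral of a regular semisimple element of $\Lie (M)$ can
be weighted by the volume of a convex polytope. Integrals of this kind make up the non-elliptic
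part of the trace formula, and to stabilize that part one needs the weighted fundamental lemma
formulated by Arthur \cite{Art3}. Its twisted version is assumed in the stabilization of the
twisted trace formula \cite{MoWa}. After \cite{AGIKMS} it is the only assumption left in the
endoscopic classification for quasi-split classical groups \cite{Art4}, see also \cite{MuSc}.

Waldspurger \cite{Wal2} reduced the twisted weighted fundamental lemma to two conjectures about
Lie algebras. The first is the standard weighted fundamental lemma. Chaudouard and Laumon
\cite{ChLa1,ChLa2} proved it for split groups, and non-split groups are the subject of a recent
preprint of Halleck-Dub\'e \cite{Hal}. The second is the non-standard weighted fundamental lemma.
It compares two groups with the same Weyl group but with long and short roots exchanged, for
instance $Sp_{2n}$ and $Spin_{2n+1}$. Its unweighted case $M = G$ is a theorem of Ng\^o
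\cite{Ngo}, reproved in \cite{GWZ}. We are not aware of an earlier proof of the weighted case,
and the goal of this paper is to give one.

Let $G'$ be the split $F$-group whose root datum is dual to that of $G$. We call it the companion
of $G$. Regular stable conjugacy classes $a$ in $\Lie (M)$ can be identified with those for the
corresponding Levi subgroup of $G'$. An orbit $\Omega$ of the Weyl group on the real cocharacters
determines, for both groups, a type of parahoric subalgebras inside the standard hyperspecial
subalgebra. The orbit $\Omega = \{0\}$ gives the hyperspecial subalgebra itself.
Let $s^G_M (a,\Omega)$ and $s^{G'}_{M'}(a,\Omega)$ be the associated stable weighted orbital
integrals, where the weights are measured against the coroot lattices. All this is defined
in Section \ref{sec:companion}. We write $p$ for the residual characteristic of $F$ and $h$ for
the largest Coxeter number of a simple factor of $G$.

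\begin{thmintro}\label{thm:A}
The equality
\[
s^G_M (a,\Omega) = s^{G'}_{M'} (a,\Omega)
\]
holds for all $M$, all $\Omega$ and all regular $a$, in each of the following cases:
\enuma{
\item $F$ has characteristic $p > 2h$;
\item $F$ has characteristic zero and $p$ exceeds a bound that does not depend on $F$.
}
\end{thmintro}

Let us recall the conjecture that motivated this. An unramified non-standard endoscopic triple
$(G_1,G_2,j_*)$ consists of two simply connected unramified $F$-groups and a Galois-equivariant
isomorphism between the rational cocharacter spaces of their maximal tori. It must match roots with
roots and coroots with coroots, up to positive rational factors that are units at $p$.

\begin{conj}\label{conj:B} \textup{\cite[Conjecture 3.7]{Wal2}} \\
Let $M_1,M_2$ be corresponding Levi subgroups and let $Y_i \in \Lie (M_i)(F)$ be $G_i$-regular
elements whose stable classes correspond. When all measures are matched by $j_*$,
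\[
s^{G_1}_{M_1}(Y_1) = c \, s^{G_2}_{M_2}(Y_2) ,
\]
where $c$ is the ratio of the covolumes of the lattices $\pi_1 (M_1)^{\mr{Gal}}$ and
$\pi_1 (M_2)^{\mr{Gal}}$.
\end{conj}

\begin{thmintro}\label{thm:C}
Conjecture \ref{conj:B} holds whenever $p$ is sufficiently large in terms of the root data and $j_*$.
\end{thmintro}

We do not make the bound on $p$ explicit. That is harmless for the trace formula, where the
lemma is needed only at almost all places. By \cite{Wal2} and Theorem \ref{thm:C}, the twisted
weighted fundamental lemma for large $p$ now follows from the standard weighted fundamental lemma
for Lie algebras alone. We neither use nor reprove the latter.\\

Our approach has a parallel in the work of Solleveld \cite{Sol}. He compares a ramified simple
$p$-adic group with a companion group, whose local Dynkin diagram is the same up to the direction
of the arrows. At a suitable special vertex the two reductive quotients have types $(B_n,C_n)$,
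$(C_n,B_n)$, $(F_4,F_4)$ or $(G_2,G_2)$, which are exactly the nontrivial cases of Conjecture
\ref{conj:B}. No homomorphism relates the two groups. Instead he expresses volumes of corresponding
parahoric subgroups as numbers of points of algebraic groups over the residue field, and uses that
these numbers notice neither isogenies nor duality \cite[Proposition 2.1]{Sol}. We use a similar
invariance for weighted orbital integrals. So we must first turn those into volumes of algebraic groups,
and the groups that do the job are abelian varieties.

The tools for this are due to others. We use Ng\^o's analysis of the Hitchin fibration \cite{Ngo},
its truncation by Chaudouard and Laumon \cite{ChLa1} and its parabolic version \cite{Yun}.
Groechenig, Wyss and Ziegler \cite{GWZ} had the idea to compute a singular Hitchin fibre by
$p$-adic integration over the nearby smooth fibres, and to compare dual groups in that way.
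They did so for anisotropic fibres. We do it for truncated fibres that are not anisotropic.

In Section \ref{sec:mild} we check Theorem \ref{thm:A} by hand for the mildest singularities.
In Section \ref{sec:global} we spread a given $a$ out over the projective line, so that it is mild at
all other places. This gives global stable weighted orbital integrals $S^\Psi$, indexed by
subsystems $\Psi$ of the root system $\Phi$. In Section \ref{sec:Hitchin} we define $\mc V (G)$, the
total volume of the smooth Hitchin fibres near $a$, and we show that $\mc V (G) = \mc V (G')$.
The main step is Theorem \ref{thm:5.4}:
\[
\mc V (G) = \text{constant} \cdot \sum\nolimits_{\kappa,\sigma}
S^{\{ \alpha \in \Phi \,:\, \kappa (\alpha) = 0 = \sigma (\alpha^\vee) \}} .
\]
The characters $\kappa$ of the root lattice come from automorphisms of Higgs bundles, and the
characters $\sigma$ of the coroot lattice come from the definition of the stable integrals.
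Passing to the companion group exchanges these two. Hence all terms but one cancel by induction,
and in Section \ref{sec:proof} the remaining term yields Theorem \ref{thm:A}.

\section{Companion groups and their orbital integrals}
\label{sec:companion}

We denote the ring of integers of $F$ by $\mf o$ and its residue field by $k$, with $|k| = q$.
Let $G$ be a split connected reductive group with split maximal torus $T$, root system $\Phi$ and
Weyl group $W$. Lie algebras are denoted by gothic letters. We always assume that $p > 2h$, so in
particular $p$ does not divide $|W|$.

The companion $G'$ has maximal torus $T'$ with $X_* (T') = X^* (T)$, and root system $\Phi^\vee$.
We fix a $W$-equivariant injection $j : X_* (T) \to X_* (T')$ whose cokernel has order prime to $p$.
It identifies $\mf t$ with $\mf t'$ over $\mf o$. By considering the $(-1)$-eigenspaces of
reflections, one sees that the root $\alpha^\vee$ of $G'$ becomes a unit multiple of $\alpha$.
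Objects attached to $G'$ will carry a prime.

By Lang's theorem, isogenous connected $k$-groups have equally many $k$-points. In
\cite[Proposition 2.1]{Sol} this is combined with invariance under duality, for reductive groups.
Here is the version for commutative groups. Part (b) also underlies \cite{GWZ}.

\begin{lem}\label{lem:1.1}
Let $\phi : A \to A'$ be an isogeny of degree prime to $p$, between tori or between abelian
varieties over $F$. Let $\mc N, \mc N'$ be the N\'eron models, $\omega'$ an invariant volume form
on $A'$ and $\omega = \phi^* \omega'$.
\enuma{
\item $\vol (\mc N^\circ (\mf o), |\omega|) = \vol (\mc N'^\circ (\mf o), |\omega'|)$.
\item If $A$ and $A'$ are dual abelian varieties, then
$\vol (A(F),|\omega|) = \vol (A'(F),|\omega'|)$.
}
\end{lem}
\begin{proof}
(a) There is an isogeny $A' \to A$ whose compositions with $\phi$ are multiplication by an integer
prime to $p$. Both maps extend to the N\'eron models. Hence $\phi$ induces an isomorphism of their
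Lie algebras and an isogeny $\mc N_k^\circ \to \mc N'^\circ_k$. We may assume that $\omega$ and
$\omega'$ are generators over $\mf o$. Then both volumes equal $q^{-\dim A} |\mc N^\circ (k)|$.\\
(b) The index of $\mc N^\circ (\mf o)$ in $A(F)$ is the number of Frobenius-invariants in
$\pi_0 (\mc N_{\bar k})$. Grothendieck's pairing between $\pi_0 (\mc N_{\bar k})$ and
$\pi_0 (\mc N'_{\bar k})$ is Frobenius-invariant, and it is perfect because $k$ is finite \cite{McC}.
On a finite abelian group an automorphism has as many invariants as coinvariants. So the two indices
are equal, and part (a) applies.
\end{proof}

Fix a Levi subgroup $M \supset T$, with root system $\Phi_M$ and Weyl group $W_M$. We put
\[
\pi_1 (M) = X_* (T) / \Z \Phi_M^\vee, \qquad \mf a_M = \pi_1 (M) \otimes \R, \qquad
\mf c_M = \mf t / W_M = \mf t' / W_M .
\]
The scheme $\mf c_M$ is an affine space. Let $a \in \mf c_M (F)$ and let $t$ be a geometric point of
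$\mf t$ above $a$. We call $a$ \emph{regular} if $\alpha (t) \neq 0$ for all $\alpha \in \Phi$. Then
the Galois group acts on $t$ via a homomorphism to $W_M$, and twisting $T$ by it gives an $F$-torus $J$.
The elements $X \in \mf m (F)$ with image $a$ form one stable class, and their centralizers are
canonically isomorphic to $J$. When $a \in \mf c_M (\mf o)$, Kostant's section provides such an
$X$ in $\mf m (\mf o)$.

By a \emph{subsystem} we mean a set $\Psi$ with $\Phi_M \subset \Psi \subset \Phi$ which is stable under
the reflections in its elements. It need not be closed under addition. Let $W_\Psi$ be its Weyl group
and let $G_\Psi$ be the split group with root datum $(X^* (T),\Psi,X_* (T),\Psi^\vee)$. This group
contains $M$ as a Levi subgroup, and it has a companion $G'_\Psi$ with root system $\Psi^\vee$.
We need the lattices
\[
\Lambda_\Psi = \Z \Psi^\vee / \Z \Phi_M^\vee \subset \mf a_M \qquad \text{and} \qquad
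\Lambda'_\Psi = \Z \Psi / \Z \Phi_M .
\]
A subsystem of $\Psi$ is \emph{full} in $\Psi$ if it has the same rank. It is a \emph{Levi subsystem}
if it is the intersection of $\Psi$ with a vector space.

Define $H_M : M(F) \to \mf a_M$ by $\langle \chi, H_M (m) \rangle = \log |\chi (m)|$ for
$\chi \in X^* (M)$. For a parabolic subgroup $P = MN$ of $G_\Psi$ and
$g \in m N(F) G_\Psi (\mf o)$ we put $H_P (g) = H_M (m)$. The convex hull of the points $H_P (g)$ lies in
a translate of $\Lambda_\Psi \otimes \R$. The weight $v^\Psi (g)$ is its volume, normalized so that
$\Lambda_\Psi$ has covolume 1.

Let $\Omega \subset X_* (T) \otimes \R$ be a finite $W$-stable set. Every $\lambda \in \Omega$ defines a
parabolic subgroup $Q_\Psi (\lambda)$ of $G_\Psi$, with roots $\{ \alpha \in \Psi : \alpha (\lambda) \geq 0\}$.
We put
\[
\mc B_\Psi = \bigsqcup\nolimits_{\lambda \in W_\Psi \backslash \Omega} G_\Psi / Q_\Psi (\lambda) ,
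\]
and we write $\mf q_y$ for the Lie algebra of the stabilizer of $y \in \mc B_\Psi$. Our test function
$f^\Psi$ is supported on $\mf g_\Psi (\mf o)$, where it is given by
\[
f^\Psi (X) = | \{ y \in \mc B_\Psi (k) : \text{the reduction of } X \text{ lies in } \mf q_y \} | .
\]
This is a sum of indicator functions of parahoric subalgebras. For $\Omega = \{0\}$ it is the indicator
function of $\mf g_\Psi (\mf o)$. For regular $a$ we define
\begin{equation}\label{eq:r}
r^\Psi (a) = \prod_{\alpha \in \Psi} |\alpha (t)|^{1/2} \sum_X \int_{J(F) \backslash G_\Psi (F)}
f^\Psi (\Ad (g^{-1}) X) \, v^\Psi (g) \, \mr d g .
\end{equation}
Here $X$ runs through the $M(F)$-conjugacy classes in $\mf m (F)$ with image $a$. The measures give
volume 1 to $G_\Psi (\mf o)$ and to the $\mf o$-points of the connected N\'eron model of $J$.

For $\sigma \in \Hom (\Lambda_\Psi, \Q / \Z)$ let
$\Psi_\sigma = \{ \alpha \in \Psi : \sigma (\alpha^\vee) = 0 \}$. The stable integrals $s^\Psi (a)$ are
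defined recursively by the finite sums
\begin{equation}\label{eq:s}
r^\Psi (a) = \sum_{\sigma : \Psi_\sigma \text{ full in } \Psi} s^{\Psi_\sigma} (a) .
\end{equation}
For $\Omega = \{0\}$ this is the recursion of \cite{Art3,Wal2}. Indeed, $\sigma$ can be regarded as an
element of $Z(M^\vee) / Z(G_\Psi^\vee)$, with endoscopic group $G_{\Psi_\sigma}$. The usual coefficient
\[
[Z(G_{\Psi_\sigma}^\vee) : Z(G_\Psi^\vee)]^{-1} = [\Lambda_\Psi : \Lambda_{\Psi_\sigma}]^{-1}
\]
has been absorbed in the normalization of the weights.

The same definitions for $G'_\Psi$ and $j(\Omega)$ give $r'^\Psi (a)$ and $s'^\Psi (a)$. By Lemma
\ref{lem:1.1}.a the measures on $J(F)$ and $J'(F)$ correspond under $j$. In Theorem \ref{thm:A} we wrote
$s^G_M (a,\Omega)$ for $s^\Phi (a)$ and $s^{G'}_{M'}(a,\Omega)$ for $s'^\Phi (a)$.
Like ordinary orbital integrals, these functions are locally constant on the regular set. They vanish
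outside $\mf c_M (\mf o)$, and they do not change when $a$ is scaled by an element of $\mf o^\times$.

\begin{lem}\label{lem:1.2}
\enuma{
\item The functions $r^\Psi$ and $s^\Psi$ are not affected by central isogenies of $G$ of degree prime to $p$.
\item Let $\Theta$ be a Levi subsystem of $\Psi$ and let $G_\Theta N$ be a parabolic subgroup of $G_\Psi$.
Give $\mf n (\mf o)$ volume 1. Then $\int_{\mf n (F)} f^\Psi (Y + Z) \, \mr d Z = f^\Theta (Y)$ for all
$Y \in \mf g_\Theta (F)$.
}
\end{lem}
\begin{proof}
(a) The group $G_\Psi (F)$ acts transitively on $(M \backslash G_\Psi)(F)$, so the sum of integrals in
\eqref{eq:r} is one integral over $(J \backslash G_\Psi)(F)$. This variety and the integrand are not
affected by the isogeny. The measure comes from a quotient of invariant volume forms on $G_\Psi$ and $J$,
rescaled with the volumes of the two compact groups used above. Those volumes do not change either, by Lang's
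theorem and Lemma \ref{lem:1.1}.a.\\
(b) We may assume that $Y$ is integral and work over $k$. The orbits of $G_\Theta N$ on $\mc B_\Psi$ are
indexed by $W_\Theta \backslash \Omega$. Each maps onto a component of $\mc B_\Theta$, say
$y \mapsto \bar y$, and the fibre through $y$ has $|\mf n (k)| / |(\mf n \cap \mf q_y)(k)|$ points. The
number of $Z \in \mf n (k)$ with $Y + Z \in \mf q_y$ is $|(\mf n \cap \mf q_y)(k)|$ if
$Y \in \mf q_{\bar y}$, and zero otherwise. Now sum over $y$ and divide by $|\mf n (k)|$.
\end{proof}

\section{Matching of mild orbital integrals}
\label{sec:mild}

In this section $F$ has characteristic $p$ and $\Omega = \{0\}$. We call a regular $a \in \mf c_M (\mf o)$
\emph{mild} if the set
\[
\Phi_t = \{ \alpha \in \Phi : |\alpha (t)| < 1 \}
\]
is empty or consists of one pair $\pm \alpha$. This set is Galois-stable.

\begin{lem}\label{lem:2.1}
Let $a$ be mild and let $X \in \mf m (\mf o)$ have image $a$. Let $H \subset G_\Psi$ be the connected
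reductive subgroup with maximal torus $J$ and root system $\Psi \cap \Phi_t$. Then $H$ extends to a reductive
subgroup scheme of $G_\Psi$ over $\mf o$.

Let $\mf g_{\Psi,X}$ and $\mf h_X$ be the fibres through $X$ of the adjoint quotient maps of $\mf g_\Psi$ and
$\mf h$. Then
\[
\mf g_{\Psi,X} = G_\Psi \times^H \mf h_X \qquad \text{and} \qquad
\mf g_{\Psi,X}(\mf o) = G_\Psi (\mf o) \times^{H(\mf o)} \mf h_X (\mf o) .
\]
In particular $\Ad (g^{-1}) X \in \mf g_\Psi (\mf o)$ implies $g \in H(F) G_\Psi (\mf o)$.
\end{lem}
\begin{proof}
Let $H_0 \supset T$ be the Levi subgroup of $G_\Psi$ with roots $\Psi \cap \Phi_t$, and let $W_0$ be its
Weyl group. Consider the map
\[
G_\Psi \times^{H_0} \mf h_0 \to \mf g_\Psi \times_{\mf t / W_\Psi} \mf t / W_0
\]
over the open subset of $\mf t / W_0$ where the other roots of $\Psi$ are invertible. There it is \'etale, and
by the Jordan decomposition it is bijective on geometric points. So it is an isomorphism.

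The image of $t$ lies in that open set, which is \'etale over $\mf t / W_\Psi$. Hence it is defined over an
unramified extension of $\mf o$. Over that extension we obtain an equivariant map
$\mf g_{\Psi,X} \to G_\Psi / H_0$. The image of $X$ has as stabilizer the closure of $H$, and as fibre $\mf h_X$.
This proves the statements about schemes, for they can be checked after an unramified extension. The statements
about points follow because $(G_\Psi / H)(\mf o) = G_\Psi (\mf o) / H(\mf o)$, by Lang's theorem and Hensel's lemma.
\end{proof}

By the Iwasawa decomposition, a class $X$ contributes to \eqref{eq:r} only if it meets $\mf m (\mf o)$.
Thus Lemma \ref{lem:2.1} applies to all nonzero terms.

\begin{lem}\label{lem:2.2}
Let $a$ be mild. Then $s^\Psi (a) = s'^\Psi (a)$ for every subsystem $\Psi$, and $s^{\Phi_M}(a) > 0$.
If $\Phi_t$ is empty, then $s^{\Phi_M}(a) = 1$ and $s^\Psi (a) = 0$ for $\Psi \neq \Phi_M$.
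\end{lem}
\begin{proof}
The number $s^{\Phi_M}(a) = r^{\Phi_M}(a)$ is the normalized stable orbital integral of the indicator function
of $\mf m (\mf o)$. It is positive because of Kostant's section, and it equals $s'^{\Phi_M}(a)$ by the unweighted
non-standard fundamental lemma \cite[Th\'eor\`eme 1.12.7]{Ngo}. When $\Phi_t \cap \Phi_M$ is empty, Lemma
\ref{lem:2.1} shows that only one class $X$ meets $\mf m (\mf o)$ and that $r^{\Phi_M}(a) = 1$.

Now let $\Psi \neq \Phi_M$, so that $\Lambda_\Psi \neq 0$. If $\Psi \cap \Phi_t \subset \Phi_M$, then $H \subset M$.
In that case the polytope is a point on the support of the integrand, and $r^\Psi (a) = 0$.

It remains to consider $\Phi_t = \{\pm \alpha\}$ with $\alpha \in \Psi \setminus \Phi_M$. No element of $W_M$
sends $\alpha$ to $-\alpha$, so the root subgroup $u_\alpha : \mathbb G_a \to H$ is defined over $\mf o$.
By Lemma \ref{lem:2.1} and the Iwasawa decomposition of $H(F)$, the integral in \eqref{eq:r} reduces to one over
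the elements $u_\alpha (z)$ with $|z \, \alpha (t)| \leq 1$. The polytope of $u_\alpha (z)$ is the segment from 0 to
$\log \max (1,|z|) \, \alpha^\vee$. Hence $r^\Psi (a) = 0$ if $\Lambda_\Psi$ has rank at least 2, while in rank 1
\[
r^\Psi (a) = [\Lambda_\Psi : \Z \alpha^\vee] \, c(a), \qquad
c(a) = |\alpha (t)| \int_{|z \alpha (t)| \leq 1} \log \max (1,|z|) \, \mr d z .
\]
The index is the number of $\sigma$ with $\alpha \in \Psi_\sigma$. So for $\Psi \neq \Phi_M$ the solution of
\eqref{eq:s} is
\[
s^\Psi (a) = \begin{cases}
c(a) & \text{if } \alpha \in \Psi \text{ and } \Lambda_\Psi \text{ has rank } 1, \\
0 & \text{otherwise.}
\end{cases}
\]
As $c(a)$ depends only on $|\alpha (t)|$, we find the same values for $G'$.
\end{proof}

Let $\mf E$ be the kernel of $X_* (T)_{W_M} \to \pi_1 (M)$. It is generated by the coroots of $M$, which have order
at most 2 in it. Two elements $X,X_1 \in \mf m (F)$ with the same regular image $a$ differ by a class in
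$\ker (H^1 (F,J) \to H^1 (F,M))$. Tate--Nakayama duality sends that class to an element
$\inv (X,X_1) \in \mf E$, see \cite{Kot}. The next result is a variation on \cite[Proposition 7.5]{Kot}.

\begin{lem}\label{lem:2.3}
Let $a$ be mild, with $|\alpha (t)| = q^{-1/2}$ for some $\alpha \in \Phi_M$. Let $\chi$ be a character of $\mf E$
with $\chi (\alpha^\vee) \neq 1$. Then
\[
\sum\nolimits_{X_1} \chi (\inv (X,X_1)) \int_{J(F) \backslash M(F)} 1_{\mf m (\mf o)} (\Ad (m^{-1}) X_1) \, \mr d m = 0 .
\]
\end{lem}
\begin{proof}
We may assume that $X \in \mf m (\mf o)$. By Lemma \ref{lem:2.1} the sum is a multiple of the integral of
$\chi (\inv (X,X_1))$ over $X_1 \in \mf h_X (\mf o)$, with respect to an $H$-invariant volume form.
The group $H_\ad (\mf o) = PGL_2 (\mf o)$ preserves this domain and its measure.

The preimage $J_1$ of $J$ under $SL_2 \to H$ is the norm one torus of a ramified quadratic extension $F_1 / F$.
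The group $H^1 (F,J_1) = F^\times / N_{F_1 / F}(F_1^\times)$ has order two, and Tate--Nakayama duality sends its
generator to $\alpha^\vee$. Take $\gamma \in PGL_2 (\mf o)$ whose determinant is not a square, and hence not a norm.
Then $\inv (X_1, \Ad (\gamma) X_1) = \alpha^\vee$ for all $X_1$. So the integral equals $\chi (\alpha^\vee)$ times itself.
\end{proof}

\section{Passage to a global field}
\label{sec:global}

Let $C$ be the projective line over $k$, with function field $\mb F = k(x)$ and ring of adeles $\mb A$.
We write $v_0, v_1, \infty$ for the places $x = 0, 1, \infty$ and we identify $F = k((x))$ with $\mb F_{v_0}$.
Since $p > 2h$, we can fix a regular element $\tau \in \mf t (k)$. Let $e_1, \ldots, e_n$ be homogeneous coordinates
on $\mf c_M$, of degrees $d_1,\ldots,d_n$, where $n = \dim T$.

For an even integer $d > 0$ we consider points $a \in \mf c_M (k[x])$ with $\deg e_i (a) \leq d \, d_i$ for all $i$.
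They define elements $a_v \in \mf c_M (\mf o_v)$, namely $a_v = a$ for $v \neq \infty$ and
$a_\infty = x^{-d} \cdot a$.

\begin{lem}\label{lem:3.1}
Let $a_0 \in \mf c_M (\mf o)$ be regular. There exist $d$ and $a$ such that:
\enuma{
\item $a_{v_0}$ lies in any prescribed neighbourhood of $a_0$;
\item the value of $a$ at $v_1$ is the image of $\tau$;
\item the Galois group of $\bar k (x)$ acts on a point $t$ above $a$ via the whole of $W_M$;
\item for every $\alpha \in \Phi_M$ there is a place $v \neq v_0$ at which $a_v$ is as in Lemma \ref{lem:2.3};
\item $a_v$ is mild for all $v \neq v_0$.
}
\end{lem}
\begin{proof}
Parts (a) and (b) are congruence conditions. For (d) we take a place $v$ of large degree, a uniformizer $\varpi$ and
a point $t_0 \in \mf t (k_v)$ on which only the roots $\pm \alpha$ vanish. We require $a$ to be congruent modulo
$\varpi^2$ to the image of $t_0 + \sqrt{\varpi} \, \alpha^\vee$.

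For every conjugacy class of $W_M$ we take another place of large degree, and there we prescribe a regular value of
$a$ whose Frobenius lies in that class. A subgroup of a finite group that meets all conjugacy classes is the whole
group, so $\mb F (t) / \mb F$ has Galois group $W_M$. By (b) the field $\mb F (t)$ embeds in $\mb F_{v_1}$. Hence its
field of constants is $k$, and (c) follows. We also prescribe a regular value for the reduction of $a_\infty$.

Let $Z \subset \mf c_M$ be the image of the points of $\mf t$ that lie on at least two root hyperplanes. It has
codimension at least 2, and (e) means that $a$ avoids $Z$ at all remaining places. The product
$\prod_v (1 - |Z(k_v)| \, |k_v|^{-n})$ converges to a positive number. So there is a $\delta > 0$ such that, for every
$N$ and all large $d$, a proportion at least $\delta$ of the $a$ satisfies the above conditions and avoids $Z$ at the
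remaining places of degree at most $N$. By \cite[Lemma 5.1]{Poo}, the upper density of the $a$ that meet $Z$ at some
place of degree larger than $N$ tends to 0 as $N \to \infty$.
\end{proof}

We fix such $d$ and $a$ until the end of Section \ref{sec:volume}. From now on $J$ is the $\mb F$-torus defined by $a$.
At $v_0$ we use the test functions attached to $\Omega$, and at all other places those attached to $\{0\}$.

Let $R^\Psi$ be the adelic version of \eqref{eq:r}. The sum runs over families $(X_v)_v$ of local classes above the
$a_v$, and the integral over $J(\mb A) \backslash G_\Psi (\mb A)$. The weight is formed from
$H_P (g) = \sum_v H_P (g_v)$. As $\prod_{\alpha \in \Psi} \alpha (t)$ is a section of a line bundle of degree
$d |\Psi|$, the product of the local normalizing factors is $q^{-d |\Psi| / 2}$. We also define
\begin{equation}\label{eq:S}
S^\Psi = \sum_{(\Theta_v)_v} \prod_v s^{\Theta_v}(a_v) .
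\end{equation}
Here $(\Theta_v)_v$ runs through the families of Levi subsystems of $\Psi$ with
$\bigoplus_v \Lambda_{\Theta_v} \otimes \R = \Lambda_\Psi \otimes \R$. By Lemma \ref{lem:2.2} only finitely many
places matter. The next lemma is an instance of Arthur's stable splitting formula \cite{Art2}.

\begin{lem}\label{lem:3.2}
$R^\Psi = \sum_\sigma S^{\Psi_\sigma}$, where $\sigma$ runs as in \eqref{eq:s}.
\end{lem}
\begin{proof}
The splitting formula for weighted orbital integrals \cite[\S 7 and \S 9]{Art1} and Lemma \ref{lem:1.2}.b give
\[
R^\Psi = \sum_{(\Theta_v)_v} \Big[ \Lambda_\Psi : \bigoplus\nolimits_v \Lambda_{\Theta_v} \Big] \prod_v r^{\Theta_v}(a_v) .
\]
Indeed, Arthur's coefficient is the ratio of the measures on the two sides of the direct sum decomposition.
Expand every $r^{\Theta_v}(a_v)$ by \eqref{eq:s}. The number of extensions of a character of
$\bigoplus_v \Lambda_{\Theta_v}$ to $\Lambda_\Psi$ equals the index, so
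\[
R^\Psi = \sum_{\sigma \in \Hom (\Lambda_\Psi, \Q / \Z)} \sum_{(\Theta_v)_v} \prod_v s^{\Theta_v \cap \Psi_\sigma}(a_v) ,
\]
where $\Theta_v \cap \Psi_\sigma$ must be full in $\Theta_v$ for all $v$. That forces $\Psi_\sigma$ to be full in $\Psi$.
Further, $\Theta \mapsto \Theta \cap \Psi_\sigma$ is a bijection from the Levi subsystems of $\Psi$ with this property to
the Levi subsystems of $\Psi_\sigma$. Hence the inner sum is $S^{\Psi_\sigma}$.
\end{proof}

\section{Comparison of Hitchin fibrations}
\label{sec:Hitchin}

In this section and the next, $G$ is semisimple and $\Omega = W \lambda$ is a single orbit. We write
$Q = Q_\Phi (\lambda)$ and $D = d \cdot \infty$, and $W_\lambda$ is the stabilizer of $\lambda$.

Let $\mc M$ be the stack of triples $(\mc E,\theta,\tau_1)$. Here $\mc E$ is a $G$-torsor on $C$, $\theta$ is a section
of $\ad (\mc E)(D)$, and $\tau_1$ is a regular element of $\mf t$ with the same image in $\mf t / W$ as $\theta (v_1)$.
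The Hitchin base $\mc A$ classifies the pairs formed by such a $\tau_1$ and a section of the $D$-twist of $\mf t / W$
that passes through its image at $v_1$. It is \'etale over an affine space. Our data define a point
$(a,\tau) \in \mc A (k)$.

Consider a geometric point of $\mc M$ above $(a,\tau)$. Over the generic point of $C$, the torsor $\mc E$ has a unique
reduction to $M$ for which $\theta$ lies in $\mf m$ and has image $a$. For every parabolic subgroup $P$ with Levi factor
$M$, the induced reduction to $P$ extends over $C$, and it has a degree in $\mf a_M$. We call the convex hull of these
degrees the \emph{polytope} of the point.

\begin{thm}\label{thm:4.1} \textup{\cite{ChLa1}} \\
For $\xi \in X_* (T) \otimes \R$ outside a countable union of hyperplanes, the $\xi$-stable triples form an open
substack $\mc M^\xi \subset \mc M$. It is a smooth Deligne--Mumford stack, proper over $\mc A$.
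\end{thm}

We need two features of the definition of stability. A triple whose cameral curve is irreducible is always $\xi$-stable.
By Lemma \ref{lem:3.1}.c the point $(a,\tau)$ is elliptic for $M$, and therefore a triple above it is $\xi$-stable if and
only if its polytope contains the image $\xi_M$ of $\xi$ in $\mf a_M$. (The sign convention for $\xi$ will be irrelevant.)

We also use the following results. The first three are from \cite[\S 4]{Ngo}.
\begin{enumerate}[(H1)]
\item The torsors under the regular centralizer form a smooth Picard stack $\mc P$ over $\mc A$. The open substack
$\mc M^\reg$ where $\theta$ is everywhere regular is a trivial $\mc P$-torsor. It is dense in every fibre of
$\mc M \to \mc A$.
\item Over a dense open $\mc A^\diamond \subset \mc A$ the cameral curves are smooth and irreducible and
$\mc M = \mc M^\reg$. There the automorphism groups are $Z(G)$ and the fibres of $\mc P$ have component group $\pi_1 (G)$.
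The coarse space of $\mc P^\circ$ is an abelian scheme $A$ over $\mc A^\diamond$.
\item The map $j$ identifies $\mc A$ with $\mc A'$. There are homomorphisms $\phi : \mc P \to \mc P'$ and
$\mc P' \to \mc P$ whose compositions are multiplication by an integer prime to $p$.
\item The abelian schemes $A$ and $A'$ are dual. This is due to \cite{DoPa} over $\mathbb C$ and to \cite[\S 3]{ChZh} in
positive characteristic, see also \cite{GWZ}.
\end{enumerate}

To bring in $\Omega$ we use evaluation at $v_0$, as in \cite{Yun}:
\[
\tM = \mc M \times_{[\mf g / G]} [\mf q / Q], \qquad \tA = \mc A \times_{\mf t / W} \mf t / W_\lambda .
\]
A point of $\tM$ is a quadruple $(\mc E,\theta,\tau_1,y)$, where $y$ lies in the twist of $\mc B_\Phi$ by $\mc E_{v_0}$
and $\theta (v_0) \in \mf q_y$. Let $\ad_y (\mc E)$ be the sheaf of sections of $\ad (\mc E)$ whose value at $v_0$ lies in
$\mf q_y$. Let $\tM^\xi$ and $\tM^\reg$ be the preimages of $\mc M^\xi$ and $\mc M^\reg$.

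\begin{lem}\label{lem:4.2}
\enuma{
\item $\tM^\xi$ is a smooth Deligne--Mumford stack, proper over $\mc A$. At each of its points the complex
$\ad (\theta) : \ad_y (\mc E) \to \ad_y (\mc E)(D)$ has hypercohomology only in degree 1, and that is the tangent space.
\item $\tM^\reg = \mc M^\reg \times_{\mc A} \tA$, and its complement in $\tM$ has codimension at least 2.
}
\end{lem}
\begin{proof}
(a) The map $\tM \to \mc M$ is projective, so by Theorem \ref{thm:4.1} we obtain a proper Deligne--Mumford stack.
The stated complex is its deformation complex, so $\mathbb H^0 = 0$.

Let $\mc L$ be a line bundle of negative degree. A section of $\ad (\mc E) \otimes \mc L$ that commutes with $\theta$ is
generically semisimple, and all homogeneous invariant polynomials of positive degree vanish on it. Hence it is zero. Apply this
to $\mc L = \omega_C (v_0 - D)$. By Serre duality $\mathbb H^2$ vanishes, for our complex and also for its analogue with
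$\ad (\mc E)(-v_0)$. Therefore $\tM$ is smooth, and so is the map $\mc M \to [\mf g / G]$.\\
(b) Over the regular elements of $\mf g$, the map $G \times^Q \mf q \to \mf g$ is the base change of
$\mf t / W_\lambda \to \mf t / W$. That gives the first claim. By (H1) and (H2), $\mc M \setminus \mc M^\reg$ has codimension
at least 2. The map $G \times^Q \mf q \to \mf g$ is small, hence so is its smooth base change $\tM \to \mc M$. A small map
contracts no divisor.
\end{proof}

The scheme $\tA$ is \'etale over an affine space, so it carries a nowhere vanishing volume form $\eta$. Over a Zariski
neighbourhood of $(a,\tau)$ we choose a nowhere vanishing invariant relative volume form $\omega'$ on $\mc P'$. By (H3),
$\omega = \phi^* \omega'$ is such a form on $\mc P$.

We introduce an auxiliary local field $E = k((u))$, with ring of integers $\mf o_E$. Let $\mc U$ be the set of
$b \in \tA (\mf o_E)$ whose image in $\mc A$ reduces to $(a,\tau)$ and has its generic point in $\mc A^\diamond$. We define
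\[
\mc V (G) = \int_{\mc U} \vol (A_b (E), |\omega_b|) \, |\eta| ,
\]
and similarly $\mc V (G')$ with $A'$ and $\omega'$.

\begin{prop}\label{prop:4.3}
$\mc V (G) = \mc V (G')$.
\end{prop}
\begin{proof}
The set $\mc U$ and the form $\eta$ are the same for both groups. By (H3), (H4) and Lemma \ref{lem:1.1}.b the integrands
agree at every $b$.
\end{proof}

\section{Computation of the volume}
\label{sec:volume}

Let $\xi$ be as in Theorem \ref{thm:4.1} and let $Y$ be the coarse moduli space of $\tM^\xi$. It is proper over $\mc A$.
We denote its fibre over $(a,\tau)$ by $Y_a$. As $k$ is finite, every point of $Y_a (k)$ comes from an object
$m = (\mc E,\theta,\tau,y)$ defined over $k$.

The element $\tau$ identifies the centralizer of $\theta (v_1)$ with $T$. This gives a homomorphism from the finite \'etale
group $\Gamma_m = \mr{Aut}(m)$ to $T$. It is injective, because near $v_1$ an automorphism is a torsion section of a torus.
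Thus $\Gamma_m$ is a diagonalizable subgroup of $T$, of order prime to $p$. It contains $Z(G)$, which acts trivially on
deformations of $m$. The character group of $\overline{\Gamma}_m = \Gamma_m / Z(G)$ is a quotient of $\Z \Phi$.

Let $\chi_1,\ldots,\chi_N$ be the characters of $\overline{\Gamma}_m$ on the cotangent space at $m$. For
$\kappa \in \Hom (X^* (\overline{\Gamma}_m), \Q / \Z)$ let $w_i \in (0,1]$ represent $\kappa (\chi_i)$, and put
$w_m (\kappa) = \sum_i w_i$. The next lemma is the orbifold formula of \cite{DeLo,GWZ}. For diagonalizable groups it has a
short proof.

\begin{lem}\label{lem:5.1}
$\displaystyle |\pi_1 (G)| \, \mc V (G) = \sum_{m \in Y_a (k)} \; \sum_{\kappa \in \Hom (X^* (\overline{\Gamma}_m), \Q / \Z)}
q^{-w_m (\kappa)}$.
\end{lem}
\begin{proof}
By (H1) and Lemma \ref{lem:4.2}.b, $\omega \wedge \eta$ is a nowhere vanishing volume form on $\tM^\reg$, and it extends to
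such a form on $\tM^\xi$ (over the chosen neighbourhood of $(a,\tau)$). Over $\mc A^\diamond$ it descends to $Y$. We compute
in two ways the volume of the set of points of $Y(E)$ that lie above $\mc U$.

By (H2) the fibre $Y_b$ is a union of $|\pi_1 (G)|$ torsors under $A_b$. The regular centralizer is a split torus on the formal
neighbourhood of $v_1$. Modifying the trivial torsor there by cocharacters of $T$, we find $E$-points in all components of $Y_b$.
By Fubini's theorem the volume is $|\pi_1 (G)| \, \mc V (G)$.

On the other hand, by properness each of these points extends to $\mf o_E$ and specializes to some $m \in Y_a (k)$.
The completed local ring of $Y$ at $m$ is $k[[z_1,\ldots,z_N]]^{\overline{\Gamma}_m}$, where $z_i$ has character $\chi_i$.
Our form is a unit times $\mr d z_1 \wedge \cdots \wedge \mr d z_N$. Over $\mc A^\diamond$ the group $\overline{\Gamma}_m$ acts
freely. Up to a set of measure zero, a point that specializes to $m$ therefore amounts to a $\overline{\Gamma}_m$-torsor over $E$
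together with equivariant, topologically nilpotent values of the $z_i$ on it, up to isomorphism.

By Kummer theory the torsors are classified by the pairs
\[
(c,\kappa) \in H^1 (k,\overline{\Gamma}_m) \times \Hom (X^* (\overline{\Gamma}_m), \Q / \Z) .
\]
For a given pair, the possible values are $z_i = c_i u^{w_i} y_i$, with fixed $c_i \in \bar k^\times$ and arbitrary
$y_i \in \mf o_E$. This polydisc has volume $q^{-w_m (\kappa)}$. We must divide by the order of the automorphism group
$\overline{\Gamma}_m (E) = \overline{\Gamma}_m (k)$ of the torsor. That cancels against the sum over $c$, because
$|H^1 (k,\overline{\Gamma}_m)| = |\overline{\Gamma}_m (k)|$.
\end{proof}

Let $\Psi$ be a full subsystem of $\Phi$. Quadruples above $(a,\tau)$ and their polytopes can also be defined for $G_\Psi$,
with $\mc B_\Psi$ in place of $\mc B_\Phi$. Let $N_\Psi (\xi)$ be the number of such quadruples over $k$ whose polytope contains
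$\xi_M$, each isomorphism class being counted with weight $|\mr{Aut}|^{-1}$. For $\kappa \in \Hom (\Z \Phi, \Q / \Z)$ we write
\[
\Phi^\kappa = \{ \alpha \in \Phi : \kappa (\alpha) = 0 \} .
\]

\begin{lem}\label{lem:5.2}
With $\kappa$ running over the elements of $\Hom (\Lambda'_\Phi, \Q / \Z)$ for which $\Phi^\kappa$ is full in $\Phi$,
\[
|\pi_1 (G)| \, \mc V (G) = q^{-d (n + |\Phi| / 2)} \sum\nolimits_\kappa q^{-d |\Phi^\kappa| / 2} N_{\Phi^\kappa}(\xi) .
\]
\end{lem}
\begin{proof}
We interchange the sums in Lemma \ref{lem:5.1}. All $\kappa$ that occur there have order prime to $p$. So do all $\kappa$ in the
present statement, because $p$ is a good prime. Fix $\kappa \in \Hom (\Z \Phi, \Q / \Z)$ of order prime to $p$ and put
$\Psi = \Phi^\kappa$. Let $\Gamma_\kappa \subset T$ be the common kernel of the characters in $\ker \kappa$. Then $\kappa$ occurs
for $m$ if and only if $\Gamma_\kappa \subset \Gamma_m$. The group $Z_G (\Gamma_\kappa)^\circ$ has root system $\Psi$, so we denote
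it by $G_\Psi$. The fixed points of $\Gamma_\kappa$ in $\mc B_\Phi$ form $\mc B_\Psi$.

Suppose that $\Gamma_\kappa \subset \Gamma_m$, for a geometric point $m$. Homomorphisms from a diagonalizable group to $G$ are
rigid up to conjugation, so the action of $\Gamma_\kappa$ on $\mc E$ defines a reduction of $\mc E$ to $Z_G (\Gamma_\kappa)$.
The associated $\pi_0 (Z_G (\Gamma_\kappa))$-torsor is trivial, since $C_{\bar k}$ is simply connected. Moreover $\tau$ gives it a
point above $v_1$. Hence $\mc E$ has a canonical reduction to $G_\Psi$. As $\theta$ and $y$ are fixed by $\Gamma_\kappa$, we obtain
a quadruple for $G_\Psi$. Conversely $\Gamma_\kappa$ acts on every quadruple for $G_\Psi$, because it is central in $G_\Psi$.

The characteristic of this quadruple is a lift of the image of $a$ in $\mf t / W$ to $\mf t / W_\Psi$, passing through the image of
$\tau$. It is therefore the image of the point $t \in \mf t (\mf o_{v_1})$ above $a$ that reduces to $\tau$. It is defined over
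$\bar k (x)$, so $W_M \subset W_\Psi$ by Lemma \ref{lem:3.1}.c. Every reflection in $W_\Psi$ comes from a root in $\Psi$. Hence
$\Phi_M \subset \Psi$, which means that $\kappa \in \Hom (\Lambda'_\Phi, \Q / \Z)$, and the quadruple lies above $(a,\tau)$.
The centre of $G_\Psi$ embeds in the finite group $\Gamma_m$, so $\Psi$ is full.

The reduction of $\mc E$ to $P$ is induced from its reduction to $P \cap G_\Psi$, and every parabolic subgroup of $G_\Psi$ with Levi
factor $M$ has this form. So the polytopes for $G$ and for $G_\Psi$ coincide. We have found a Frobenius-equivariant bijection from
$\{ m \in Y_a (\bar k) : \Gamma_\kappa \subset \Gamma_m \}$ to the set of isomorphism classes of quadruples for $G_\Psi$ over
$\bar k$ whose polytope contains $\xi_M$. The automorphism groups are finite, so the $k$-forms of one Frobenius-stable class have total
weight 1. Hence $\kappa$ occurs for exactly $N_\Psi (\xi)$ points of $Y_a (k)$.

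It remains to find $w_m (\kappa)$. The complex in Lemma \ref{lem:4.2}.a decomposes along the characters of $\Gamma_\kappa$. By
Riemann--Roch, each character occurs in the tangent space $d$ times as often as in $\mf g$. The subalgebra $\mf g_\Psi$ thus
contributes $d (n + |\Psi|)$ to $w_m (\kappa)$, and each pair $\pm \alpha$ outside $\Psi$ contributes $d$. Altogether
$w_m (\kappa) = d (n + |\Phi| / 2 + |\Psi| / 2)$.
\end{proof}

The relation between $N_\Psi (\xi)$ and weighted orbital integrals was discovered in \cite{ChLa1}. We only need its average over $\xi$,
but we must control how the constant depends on the group.

\begin{lem}\label{lem:5.3}
Let $\Psi$ be a full subsystem of $\Phi$. The function $N_\Psi$ is $X_* (T)$-periodic, with average
\[
\rho \, |\pi_1 (G_\Psi)| \, q^{d |\Psi| / 2} R^\Psi .
\]
The constant $\rho > 0$ does not depend on $\Psi$, and it is the same for $G$ and $G'$.
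\end{lem}
\begin{proof}
Split groups over $\mb F$ satisfy the Hasse principle \cite{Har}, so every $G_\Psi$-torsor on $C$ is generically trivial. Hence
a triple above $(a,\tau)$ is given by an $M(\mb F)$-class of elements $X \in \mf m (\mb F)$ with image $a$, and a double coset
$g \in J(\mb F) \backslash G_\Psi (\mb A) / \prod_v G_\Psi (\mf o_v)$ for which $\Ad (g^{-1}) X$ is integral. Here and below the
component of $X$ at $\infty$ is multiplied by $x^{-d}$. The number of choices for $y$ is given by the test function at $v_0$.
Up to a sign, the polytope $\Pi (g)$ is the convex hull of the $H_P (g) / \log q$. With $f$ the product of the local test functions,
\[
N_\Psi (\xi) = \sum\nolimits_X \int_{J(\mb F) \backslash G_\Psi (\mb A)} f(\Ad (g^{-1}) X) \, 1_{\Pi (g)}(\xi_M) \, \mr d g .
\]
The group $J(\mb A)$ translates the polytopes by the elements of the lattice $L = \pi_1 (M) / \pi_1 (M)_\tor$. All of $L$ occurs,
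because $J$ splits at the rational place $v_1$. Let $J(\mb A)^1$ be the kernel of $J(\mb A) \to L$. Then
\[
N_\Psi (\xi) = \vol (J(\mb F) \backslash J(\mb A)^1) \sum\nolimits_X \int_{J(\mb A) \backslash G_\Psi (\mb A)}
f(\Ad (g^{-1}) X) \, |\Pi (g) \cap (\xi_M + L)| \, \mr d g .
\]
This is periodic in $\xi$, and the last factor has average $[L : \Lambda_\Psi] (\log q)^{-\dim \mf a_M} v^\Psi (g)$.

Next we pass from global to local classes, as in \cite{Kot}. Fix one global $X$. By Tate--Nakayama duality and the Hasse principle for
$M$, a family $(X_v)_v$ comes from a global class if and only if $\sum_v \inv (X,X_v) = 0$ in $\mf E$. In that case it comes from
exactly $|\ker^1 (\mb F,J)|$ classes. We detect this condition by averaging over the characters $\chi$ of $\mf E$.

If $\chi \neq 1$, then $\chi (\alpha^\vee) \neq 1$ for some $\alpha \in \Phi_M$. Let $v$ be the associated place from Lemma
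\ref{lem:3.1}.d. By Lemma \ref{lem:2.1} the integrand vanishes unless $g_v \in M(\mb F_v) G_\Psi (\mf o_v)$, and then the weight does
not depend on $g_v$. So the term for $\chi$ has the sum from Lemma \ref{lem:2.3} as a factor, and it vanishes. The term for $\chi = 1$
is $q^{d |\Psi| / 2} R^\Psi$. We conclude that the average of $N_\Psi$ is
\[
\frac{|\ker^1 (\mb F,J)| \, \vol (J(\mb F) \backslash J(\mb A)^1)}{(\log q)^{\dim \mf a_M}} \cdot
\frac{[L : \Lambda_\Psi]}{|\mf E|} \cdot q^{d |\Psi| / 2} R^\Psi .
\]
From $|(X_* (T)_{W_M})_\tor| = |\mf E| \, |\pi_1 (M)_\tor|$ and $|\pi_1 (M)_\tor| \, [L : \Lambda_\Psi] = |\pi_1 (G_\Psi)|$ we get
the stated formula, with
\[
\rho = \frac{|\ker^1 (\mb F,J)| \, \vol (J(\mb F) \backslash J(\mb A)^1)}{|(X_* (T)_{W_M})_\tor| \, (\log q)^{\dim \mf a_M}} .
\]
The Tamagawa number of $J$ is $|(X_* (T)_{W_M})_\tor| / |\ker^1 (\mb F,J)|$ by Ono's formula, see \cite[\S IV.3]{Oes}. Its definition
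involves the index of the image of $J(\mb A)$ in $L$, which is 1. So, up to a factor that depends only on $q$ and $\dim \mf a_M$,
$\rho$ is the ratio of our measure on $J(\mb A)$ to the Tamagawa measure.

That ratio is determined by the Artin L-function of $J$ and by the volumes of the connected N\'eron models at all places, for one global
volume form. The map $j$ gives an isogeny $J \to J'$ of degree prime to $p$. It preserves the L-function, and by Lemma \ref{lem:1.1}.a
it preserves these volumes. Hence $\rho = \rho'$.
\end{proof}

\begin{thm}\label{thm:5.4}
Put $\Phi^\kappa_\sigma = \{ \alpha \in \Phi : \kappa (\alpha) = 0 = \sigma (\alpha^\vee) \}$. Then
\[
\mc V (G) = \rho \, q^{-d (n + |\Phi| / 2)} \sum\nolimits_{\kappa,\sigma} S^{\Phi^\kappa_\sigma} ,
\]
where $(\kappa,\sigma)$ runs over the pairs in $\Hom (\Lambda'_\Phi,\Q / \Z) \times \Hom (\Lambda_\Phi,\Q / \Z)$ for which
$\Phi^\kappa_\sigma$ is full in $\Phi$.
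\end{thm}
\begin{proof}
Lemma \ref{lem:5.2} holds for almost all $\xi$, and its left hand side does not depend on $\xi$. We average it by means of Lemma
\ref{lem:5.3}. As $|\pi_1 (G_\Psi)| = |\pi_1 (G)| \, [\Lambda_\Phi : \Lambda_\Psi]$, we find
\[
\mc V (G) = \rho \, q^{-d (n + |\Phi| / 2)} \sum\nolimits_\kappa [\Lambda_\Phi : \Lambda_{\Phi^\kappa}] \, R^{\Phi^\kappa} .
\]
Now apply Lemma \ref{lem:3.2}, and note that every character of $\Lambda_{\Phi^\kappa}$ has exactly
$[\Lambda_\Phi : \Lambda_{\Phi^\kappa}]$ extensions to $\Lambda_\Phi$.
\end{proof}

\section{The non-standard weighted fundamental lemma}
\label{sec:proof}

\emph{Proof of Theorem \ref{thm:A} in positive characteristic}\\
We use induction on $|\Phi|$, the case of a torus being trivial. Both sides are additive in $\Omega$, so we may assume that $\Omega$ is
one orbit. Up to central isogenies of degree prime to $p$, each of $G$ and $G'$ is a product of a torus and a semisimple group, and a
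multiple of $j$ by an integer prime to $p$ respects these products. The torus only imposes that the central component of $a$ is integral.
By Lemma \ref{lem:1.2}.a we may therefore assume that $G$ is semisimple.

Let $a_0 \in \mf c_M (F)$ be regular. We may assume that it is integral, for otherwise both sides vanish. Choose $a$ as in Lemma
\ref{lem:3.1}, with $a_{v_0}$ so close to $a_0$ that $s^\Phi$ and $s'^\Phi$ do not distinguish them.

Passing from $G$ to $G'$ exchanges $\Lambda_\Phi$ with $\Lambda'_\Phi$, and hence the roles of $\kappa$ and $\sigma$. So Proposition
\ref{prop:4.3} and Theorem \ref{thm:5.4} give
\begin{equation}\label{eq:mirror}
\sum\nolimits_{\kappa,\sigma} S^{\Phi^\kappa_\sigma} = \sum\nolimits_{\kappa,\sigma} S'^{\Phi^\kappa_\sigma} ,
\end{equation}
with the same index set on both sides. The index set in \eqref{eq:S} is also the same for $G$ and $G'$.

We know that $s^\Theta (a_v) = s'^\Theta (a_v)$ for $v \neq v_0$ by Lemma \ref{lem:2.2}. For $v = v_0$ and $\Theta \neq \Phi$ we know it
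by the induction hypothesis, applied to $G_\Theta$. Hence $S^\Psi = S'^\Psi$ for all $\Psi \neq \Phi$. Since
$\Phi^\kappa_\sigma = \Phi$ only when $\kappa$ and $\sigma$ are zero, \eqref{eq:mirror} reduces to $S^\Phi = S'^\Phi$. In this equality
all terms of \eqref{eq:S} cancel, except the one with $\Theta_{v_0} = \Phi$. What remains is
\[
s^\Phi (a_0) \prod\nolimits_{v \neq v_0} s^{\Phi_M}(a_v) = s'^\Phi (a_0) \prod\nolimits_{v \neq v_0} s'^{\Phi_M}(a_v) .
\]
By Lemma \ref{lem:2.2} the two products are equal and nonzero. \qed \\

\emph{Proof of Theorem \ref{thm:A} in characteristic zero}\\
As in the proof of Lemma \ref{lem:1.2}.a, $r^\Psi (a)$ is an integral of $f^\Psi v^\Psi$ over the $F$-points of a fibre of
$\mf g_\Psi \to \mf t / W_\Psi$. Its measure, including the normalizing factor, is a multiple of the one given by the quotient of the
standard volume forms on $\mf g_\Psi$ and $\mf t / W_\Psi$. That multiple is $q^{\dim G_\Psi} |G_\Psi (k)|^{-1}$ times a factor that
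depends only on $J$. By Lemma \ref{lem:1.1}.a the last factor is the same for $J'$, so it can be dropped from the identity. So can the
common power of $\log q$ in the weights.

It is shown in \cite{CHL} that such weighted orbital integrals are specializations of constructible motivic functions of $a$. Only the
definability of the lattice is used, so this includes parahoric subalgebras. The transfer principle \cite{ClLo,CHL} says that, for $p$
large, the vanishing of such a function over $F$ depends only on the residue field of $F$. Thus part (b) follows from part (a).
Another treatment of the change of characteristic for weighted orbital integrals is given in \cite{Wal3}. \qed \\

\emph{Proof of Theorem \ref{thm:C}}\\
Normalize the weights for $G_i$ so that $\pi_1 (M_i)^{\mr{Gal}}$ has covolume 1. Then Conjecture \ref{conj:B} becomes the equality
$s^{G_1}_{M_1}(Y_1) = s^{G_2}_{M_2}(Y_2)$. Both sides are multiplicative for direct products. Restriction of scalars along an unramified
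extension preserves the groups of rational points, the hyperspecial subalgebras and the index set of the recursion, and it rescales the
weights on both sides by the same factor.

By \cite[\S 1.7]{Wal1}, every non-standard triple is a product of restrictions of scalars of absolutely simple triples, of two kinds.
In the first kind $G_1 = G_2$ and $j_*$ is a scalar, which is a unit at $p$. Then the equality holds because the integrals do not change
when $Y_1$ is multiplied by a unit.

In the second kind the types are $(B_n,C_n)$, $(C_n,B_n)$, $(F_4,F_4)$ or $(G_2,G_2)$, and $j_*$ exchanges long and short roots.
These Dynkin diagrams have no nontrivial automorphisms, so both groups are split, and $G_2$ is the simply connected cover of the companion
of $G_1$. A multiple of $j_*$ by an integer prime to $p$ can serve as $j$. Moreover $\pi_1 (M_1) = \Lambda_\Phi$ and
$\pi_1 (M_2) = \Lambda'_\Phi$, so the weights are normalized as in Section \ref{sec:companion}. By Lemma \ref{lem:1.2}.a the required
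equality is Theorem \ref{thm:A} with $\Omega = \{0\}$. \qed

\end{document}
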